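\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{definition*}{Definition}

\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\cE{\mathcal E}
\def\cB{\mathcal B}
\def\cR{\mathcal R}
\def\cO{\mathcal O}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cQ{\mathcal Q}
\def\cV{\mathcal V}
\def\ord{{\rm ord}}

\title{Holonomic formal groups and Weil numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We prove that a one-dimensional formal group law of finite height over $\Z_p$, or over a finite unramified extension, has a coordinate in which its invariant differential is holonomic if and only if its Frobenius endomorphism is a Weil number. More generally, if a $p$-integral holonomic sequence satisfies congruences of Atkin and Swinnerton-Dyer type or of Dwork type, then the $p$-adic numbers defined by these congruences are algebraic and satisfy the Riemann hypothesis.

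The sequence is not assumed to come from geometry. Its differential equation may have arbitrary $p$-adic polynomial coefficients, irregular singularities and arbitrary exponents, and only one prime is used.

\section{Introduction}

Let $q$ be a power of a prime $p$ and let $R=W(\F_q)$. The Frobenius automorphism $\sigma$ of $R[1/p]$ acts on power series, with $\sigma(x)=x^p$. Let $F(x,y)$ be a one-dimensional formal group law over $R$ of finite height $h$, with logarithm
\[
f(x)=\sum_{n\ge1}\frac{b_{n-1}}{n}\,x^n,\qquad b_n\in R,\quad b_0=1 .
\]
Its strict isomorphism class is determined by the Eisenstein polynomial $\Psi_F(T)=p-\sum_{i=1}^h\alpha_iT^i$ for which $\Psi_F(\sigma)f\in pR[[x]]$. Vlasenko \cite{V} characterized the sequences $\{b_n\}$ which occur by means of congruences, and expressed the $\alpha_i$ as $p$-adic limits. For $R=\Z_p$ and $h=1$ one has $\Psi_F(T)=p-\alpha T$ with
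\begin{equation}\label{limit}
\alpha=\lim_{s\to\infty} b_{p^s-1}/b_{p^{s-1}-1}.
\end{equation}
Every $p$-adic unit occurs here, as one sees from $f(x)=\sum_s\alpha^sx^{p^s}/p^s$. But for the Artin--Mazur and hypergeometric laws in \cite{V} the limit is algebraic, and the known explanation is that it is an eigenvalue of Frobenius on the cohomology of a variety. In these examples $\{b_n\}$ also satisfies a linear recurrence with polynomial coefficients. We shall show that the recurrence alone is enough.

\begin{definition*}
A power series, or its sequence of coefficients, is \emph{holonomic of order at most $r$} if the series satisfies a non-zero linear differential equation of order at most $r$ with polynomial coefficients. A formal group law is \emph{holonomic} if its logarithm is holonomic.

A number $\alpha\in\overline\Q_p$ is a \emph{$q$-Weil number of weight $w\in\Z$} if $q^m\alpha$ is an algebraic integer for some $m$ and all complex conjugates of $\alpha$ have absolute value $q^{w/2}$.
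\end{definition*}

A sequence is holonomic exactly when it satisfies a linear recurrence with polynomial coefficients. The $q$-Weil numbers form a multiplicative group. The Frobenius endomorphism $x\mapsto x^q$ of the reduction of $F$ lies in a division algebra over $\Q_p$, so its minimal polynomial $P_F\in\Z_p[T]$ is irreducible. When $R=\Z_p$ this polynomial is $\Psi_F$ up to a unit.

\begin{theorem}\label{thm:fg}
A formal group law $F$ of finite height over $W(\F_q)$ is strictly isomorphic over $W(\F_q)$ to a holonomic law if and only if the roots of $P_F$ are $q$-Weil numbers.
\end{theorem}

The necessity comes from a statement about sequences. From now on $K$ is a finite extension of $\Q_p$. We normalize the absolute value by $|p|=1/p$ and the valuation $\ord_q$ by $\ord_q(q)=1$.

\begin{theorem}\label{thm:main}
Let $A(x)=\sum_{n\ge0}a_nx^n\in K[[x]]$ be holonomic of order at most $r$, and let $\alpha\in K^\times$. Suppose that the numbers $\alpha^{-s}a_{nq^s}$ $(n,s\ge0)$ are bounded, that the limits
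\[
a_n^\infty=\lim_{s\to\infty}\alpha^{-s}a_{nq^s}
\]
exist for all $n$, and that they are not all zero. Then:
\begin{itemize}
\item[(i)] The series $A_\infty=\sum a_n^\infty x^n$ and its derivatives span an overconvergent $F$-isocrystal of rank at most $r$ on an open subset of $\mathbb A^1_{\F_q}$, with Frobenius given by $x\mapsto x^q$. Its Frobenius eigenvalues at closed points are Weil numbers.
\item[(ii)] $\alpha$ is a $q$-Weil number of weight at most $r+2\lfloor\ord_q\alpha\rfloor$.
\end{itemize}
\end{theorem}

This applies to congruences of Atkin and Swinnerton-Dyer type with any number of terms, and to supercongruences of any order.

\begin{corollary*}
Let $\{a_n\}$ be a bounded holonomic sequence in $K$ and let $k\ge1$. Suppose that for some monic polynomial $P=T^D+c_1T^{D-1}+\dots+c_D\in K[T]$ and some constant $C$ one has
\begin{equation}\label{ASD}
|a_{q^Dn}+c_1a_{q^{D-1}n}+\dots+c_Da_n|\le C\,|n|^k\qquad\text{for all }n\ge1 .
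\end{equation}
If $P$ has the least possible degree, then all its roots are $q$-Weil numbers.
\end{corollary*}

The proof also shows that these roots satisfy $q^{-k}<|\alpha|\le1$. There is no other restriction on a root.

\begin{theorem}\label{thm:converse}
Let $k\ge1$ and let $\alpha$ be a $q$-Weil number with $q^{-k}<|\alpha|\le1$. Then over a suitable $K$ there is a bounded holonomic sequence for which $T-\alpha$ is the polynomial of least degree in~\eqref{ASD}. One can take $a_n=n^{-m}u_n^{\,w}$, where $m,w$ are positive integers and $\sum u_nx^n$ is an algebraic function.
\end{theorem}

The main step is made in Section~\ref{sec:limit}, where we show that $A_\infty$ satisfies a differential equation with overconvergent coefficients. In Section~\ref{sec:weights} we construct a Frobenius structure on this equation, and deduce Theorem~\ref{thm:main} and its corollary with the help of the Langlands correspondence for isocrystals. Theorems~\ref{thm:converse} and~\ref{thm:fg} are proved in Section~\ref{sec:construction}. Section~\ref{sec:appl} treats the limits~\eqref{limit}, Dwork's congruences and some examples.

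\bigskip

{\bf Relation to the existing literature.} Congruences for holonomic sequences are usually derived from a geometric or hypergeometric description, see \cite{Dw69,Ho72,Ka,SB,St,MV,BV}, or from a Frobenius structure which is assumed to exist \cite{VM}. We go in the opposite direction. To our knowledge it was not known that the limit~\eqref{limit} is algebraic for every holonomic law of height one, even one with $b_n\in\Z$.

Christol \cite{C} showed that a solvable $p$-adic differential equation has an infinite sequence of Frobenius antecedents. In general this sequence is not periodic; see \cite[\S2.3.3]{CFV} for a recent discussion. Section~\ref{sec:limit} can be viewed as the construction of a limit point of this sequence, although antecedents do not appear in it explicitly. It relies on two theorems of Dwork and Robba. The purity in Section~\ref{sec:weights} rests on the work of Deligne, Lafforgue, Kedlaya and Abe. The existence results use the Honda--Tate theorem, the classical method of expanding differentials on a curve at a point \cite{Ka}, and Honda's theory of formal groups \cite{Ho70}.

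The conjecture of Bombieri and Dwork predicts that an integer holonomic sequence of exponential growth comes from geometry. We do not prove this, and we do not claim that the differential equation of $A$ itself has a Frobenius structure. The Frobenius structure which we obtain belongs to the limit $A_\infty$.

\section{A differential equation for the limit}\label{sec:limit}

Let $\cO$ be the ring of integers of $K$. Let $\cE$ be the field of series $\sum_{n\in\Z}c_nx^n$ with bounded coefficients $c_n\in K$ which tend to $0$ as $n\to-\infty$. It is complete for the absolute value $\|\sum c_nx^n\|=\max|c_n|$. We write $\cB=\cE\cap K[[x]]$ for the ring of bounded power series and $E$ for the closure of $K(x)$ in $\cE$. The operators
\[
\theta=x\frac{d}{dx},\qquad (\varphi y)(x)=y(x^q),\qquad U\Bigl(\sum c_nx^n\Bigr)=\sum c_{qn}x^n
\]
on $\cE$ satisfy $\theta\varphi=q\varphi\theta$ and $U\theta=q\theta U$, and for every $s\ge0$
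\begin{equation}\label{Uid}
U^s(y\,\varphi^sz)=(U^sy)\,z,\qquad \|y\|=\max_{0\le n<q^s}\|U^s(x^{-n}y)\| .
\end{equation}
For a continuous function $\eta:\Z_p\to K$ we denote by $\eta(\theta)$ the operator which multiplies the $n$th coefficient by $\eta(n)$. Its norm is at most $\sup|\eta|$. In particular, the operators $\partial_n=\binom{\theta}{n}=\frac{x^n}{n!}(\frac{d}{dx})^n$ have norm at most $1$.

We need to measure overconvergence. Fix $d\ge1$ prime to $p$ and put $\Delta=x(x^d-1)$. Let $V_n$ be the $\cO$-span of the functions $x^i/\Delta^n$ with $0\le i\le n(d+2)$. These functions are orthonormal in $\cE$, and we have $V_n\subset V_{n+1}$, $V_nV_m\subset V_{n+m}$ and $\theta V_n\subset V_{n+1}$. For positive integers $N,L$ put
\[
W(N,L)=\Bigl\{\sum_{j\ge0}p^jv_j\;:\;v_j\in V_{N+Lj}\Bigr\}.
\]
This is a compact $\cO$-submodule of $E$, because it is a continuous image of a product of compact modules. The $K$-span $\cR_d$ of all $W(N,L)$ is the Monsky--Washnitzer algebra of $X_d=\operatorname{Spec}\F_q[x,1/\Delta]$ with coefficients in $K$. It is stable under $\theta$ and $\varphi$. The union $E^\dagger=\bigcup_d\cR_d$ is a field, namely the local ring of the Berkovich line at the Gauss point.

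\begin{lemma}\label{lem:W}
\begin{itemize}
\item[(i)] $W(N,L)\,W(N',L)\subset W(N+N',L)$ and $\theta W(N,L)\subset W(N+1,L)$.
\item[(ii)] Let $j\ge0$ and $c\ge1$ be integers. If $y\in p^{-N(j+1)}W(N(j+1),L)$ and $\|y\|\le p^{-\lfloor j/c\rfloor}$, then $y\in W(N',N')$ with $N'=(2L+1)cN$.
\item[(iii)] $U^s\bigl(x^{-n}W(Nq^s,Nq^s)\bigr)\subset W(N,N)$ for $0\le n<q^s$. In particular, $U$ preserves $\cR_d$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is clear.

(ii) Suppose that $z=\sum p^lv_l\in W(N_0,L)$ and $\|z\|\le p^{-m}$. Then $p^{-m}\sum_{l\le m}p^lv_l$ has norm at most $1$, so it lies in $V_{N_0+Lm}$ by orthonormality. Hence $z\in p^mW(N_0+Lm,L)$. Put $i=\lfloor j/c\rfloor$ and apply this to $z=p^{N(j+1)}y$ with $m=N(j+1)+i$. Since $i\le N(j+1)$ and $j+1\le c(i+1)$, we get
\[
y\in p^iW\bigl((2L+1)N(j+1),L\bigr)\subset p^iW\bigl(N'(i+1),L\bigr)\subset W(N',N').
\]

(iii) Put $Q=q^s$ and write $\Delta(x)^Q=\Delta(x^Q)-p\,\delta(x)$, where $\delta\in\Z[x]$ has degree at most $Q(d+1)$. An element of $V_{mQ}$ has the form
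\[
\frac{P(x)}{\Delta(x)^{mQ}}=\sum_{l\ge0}\binom{m+l-1}{l}\,p^l\,\frac{P(x)\,\delta(x)^l}{\Delta(x^Q)^{m+l}},\qquad \deg P\le mQ(d+2).
\]
Here $U^s(x^{-n}P\delta^l)$ is a polynomial of degree at most $(m+l)(d+2)$. By~\eqref{Uid} we obtain $U^s(x^{-n}V_{mQ})\subset W(m,1)$. It remains to take $m=N(j+1)$, multiply by $p^j$ and sum over $j$.
\end{proof}

A finite-dimensional differential module over $E$ is called \emph{solvable} if $\limsup\|\partial_ng\|^{1/n}\le1$ for each of its elements $g$. We use the following two theorems.
\begin{itemize}
\item[(D1)] Every finite-dimensional differential module over $E^\dagger$ is a direct sum $M_1\oplus M_2$, where $M_1\otimes E$ is solvable and $M_2\otimes E$ has no non-zero solvable subquotient. This is a consequence of the decomposition by spectral radii of Dwork and Robba (\cite{DR77}, \cite[Theorem 4.1.1]{PP}).
\item[(D2)] In a solvable module of dimension $r$ one has $\|\partial_ng\|=O(n^{r-1})$ for every $g$ (\cite{Dw73}, \cite{DR80}).
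\end{itemize}

\begin{lemma}\label{lem:growth}
Let $M\subset\cE$ be a $\theta$-stable $E^\dagger$-subspace of finite dimension $r$, with a fixed basis, and let $g\in M$. There are integers $d,L,C$ such that for all $n\ge0$ the coordinates of $\partial_ng$ have norm at most $C(n+1)^r$ and lie in $p^{-C(n+1)}W(C(n+1),L)$.
\end{lemma}

\begin{proof}
Write $M=M_1\oplus M_2$ as in (D1). The $E$-span of $M_2$ in $\cE$ is a quotient of $M_2\otimes E$. It is solvable, because $\|\partial_n\|\le1$ on $\cE$ and all norms on a finite-dimensional $E$-vector space are equivalent. Therefore $M_2=0$, and the bound on the norms follows from (D2).

Choose $d,L,C_0$ such that the coordinates of $g$ and the entries of the matrix of $\theta$ lie in $p^{-C_0}W(C_0,L)$. By Lemma~\ref{lem:W}(i) and induction, the coordinates of $\theta(\theta-1)\cdots(\theta-n+1)g$ lie in $p^{-C_0(n+1)}W(C_0(n+1),L)$. Finally, $\ord_p(n!)\le n$.
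\end{proof}

Let $\chi_s$ be the characteristic function of $q^s\Z_p$.

\begin{lemma}\label{lem:mahler}
Let $\eta(z)=\chi_s(z)(z/q^s)^i$ have the Mahler expansion $\sum_nc_n\binom zn$. Then $c_n\in\Z_p$, and $p^J\mid c_n$ whenever $n\ge q^s(J+i)$.
\end{lemma}

\begin{proof}
Let $\tau$ be the shift by $1$, so that $c_n=((\tau-1)^n\eta)(0)$. We have $(\tau-1)^{q^s}\equiv\tau^{q^s}-1$ modulo $p\Z[\tau]$ and $(\tau^{q^s}-1)^{i+1}\eta=0$. By the binomial theorem $(\tau-1)^{q^s(J+i)}\eta\equiv0$ modulo $p^J$.
\end{proof}

\begin{proposition}\label{prop:ode}
Under the assumptions of Theorem~\ref{thm:main}, the series $A_\infty,\theta A_\infty,\dots,\theta^rA_\infty$ are linearly dependent over $E^\dagger$.
\end{proposition}

The idea is to find an approximate differential equation for $\varphi^sU^sA$ whose coefficients have degree $O(q^s)$. Applying $U^s$ turns it into an equation of bounded degree, and then one can pass to the limit. The difficulty is to keep the equation from tending to zero, and we achieve this only for a suitable infinite set of values of $s$.

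\begin{proof}
Put $A_s=\alpha^{-s}U^sA$. After scaling $A$ we may assume that $\|A_s\|\le1$ for all $s\ge0$. Fix an integer $\kappa\ge1$ with $|\alpha|\ge p^{-\kappa}$. Let $M\subset\cE$ be the $E^\dagger$-span of the derivatives of $A$. Decreasing $r$ if necessary, we may assume that $A,\theta A,\dots,\theta^{r-1}A$ is a basis of $M$. For an integer $N\ge1$ define the $\cO$-module
\[
\Lambda(N)=\bigl\{P(\theta)A\;:\;P\in K[T],\ \deg P\le N,\ \sup\nolimits_{\Z_p}|P|\le N^\kappa,\ \|P(\theta)A\|\le1\bigr\}\subset M .
\]
These modules increase with $N$. Below, $C_1,C_2,\dots$ are positive integers which do not depend on $s$, $j$ or $N$.

\medskip
\emph{Step 1. Truncation.} We claim that for $s\ge1$ and $0\le i\le r$ one can write
\begin{equation}\label{expansion}
\varphi^s(\theta^iA_s)=\sum_{j\ge0}p^jg_j\qquad\text{with}\quad g_j\in\Lambda\bigl(C_1q^s(j+1)\bigr).
\end{equation}
The left-hand side equals $\alpha^{-s}\eta(\theta)A$, where $\eta(z)=\chi_s(z)(z/q^s)^i$. Let $J\ge1$. By Lemma~\ref{lem:mahler} there are polynomials $P_0,\dots,P_s$ which map $\Z_p$ to $\Z_p$ and satisfy, as functions on $\Z_p$,
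\begin{align*}
P_0&\equiv\eta\mod p^J, & \deg P_0&\le q^s(J+r),\\
P_l&\equiv\chi_l\mod p^{J+\kappa(s-l+1)}, & \deg P_l&\le q^l\bigl(J+\kappa(s-l+1)\bigr)\qquad(1\le l\le s).
\end{align*}
Put $P^{(J)}=\alpha^{-s}P_0P_1\cdots P_s$. Its degree is at most $q^s(3J+4\kappa+r)\le C_1q^sJ$, and
\begin{equation}\label{Papprox}
\alpha^sP^{(J)}\equiv\eta\mod p^J .
\end{equation}
Moreover,
\begin{equation}\label{Aapprox}
\|P^{(J)}(\theta)A-\alpha^{-s}\eta(\theta)A\|\le p^{-J}.
\end{equation}
To see this, consider the coefficient of $x^n$. If $q^s\mid n$, then $|\alpha^{-s}a_n|\le1$ and we use~\eqref{Papprox}. Otherwise $\eta(n)=0$. Let $l<s$ be maximal with $q^l\mid n$. Then $|a_n|\le|\alpha|^l$ and $|P_{l+1}(n)|\le p^{-J-\kappa(s-l)}$, whence $|P^{(J)}(n)a_n|\le p^{-J}$.

Put $P^{(0)}=0$ and $g_j=p^{-j}(P^{(j+1)}-P^{(j)})(\theta)A$. By~\eqref{Aapprox} we have $\|g_j\|\le1$ and the series in~\eqref{expansion} has the right sum. By~\eqref{Papprox} the polynomial defining $g_j$ is bounded on $\Z_p$ by $|\alpha|^{-s}\le q^{\kappa s}$. This proves the claim.

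\medskip
\emph{Step 2. The choice of $s$.} For $r$ elements of $M$ we denote by $[\,\cdot,\dots,\cdot\,]\in E^\dagger$ their determinant in the fixed basis. By Mahler's theorem an element of $\Lambda(N)$ has the form $\sum_{n\le N}c_n\partial_nA$ with $|c_n|\le N^\kappa$. Lemmas~\ref{lem:growth} and~\ref{lem:W}(i) therefore give $d$ and $L$ such that, for all $N\ge2$, every determinant of $r$ elements of $\Lambda(N)$
\begin{equation}\label{dets}
\text{has norm at most }N^{C_2}\text{ and lies in }p^{-C_2N}W(C_2N,L).
\end{equation}
Let $\mu(N)$ be the largest norm of such a determinant. For $N\ge r$ the fixed basis lies in $\Lambda(N)$, so $\mu(N)\ge1$.

Put $\nu=C_2+1$. The numbers $\mu(q^s)q^{-\nu s}$ are positive for $q^s\ge r$ and tend to $0$. Hence infinitely many of them are at least as large as all the later ones. (This is the device of P\'olya peaks from function theory.) Let $S$ be the set of the corresponding indices $s\ge1$. Since $\mu$ is non-decreasing, we have
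\begin{equation}\label{peak}
\mu(Jq^s)\le(qJ)^\nu\mu(q^s)\qquad\text{for all }s\in S\text{ and all integers }J\ge1 .
\end{equation}

\medskip
\emph{Step 3. A uniform presentation.} For $s\in S$ choose $e_1,\dots,e_r\in\Lambda(q^s)$ with $\|[e_1,\dots,e_r]\|=\mu(q^s)$. Choose $\lambda\in\cO$ such that $u_s=\lambda[e_1,\dots,e_r]$ has norm $1$. Cramer's rule gives for every $g\in M$
\[
u_s\,g=\sum_{t=1}^r\ell_t(g)\,e_t,\qquad \ell_t(g)=\lambda\,[e_1,\dots,e_{t-1},g,e_{t+1},\dots,e_r].
\]
We apply this to the elements $g_j$ in~\eqref{expansion}. By~\eqref{peak} we have $\|\ell_t(g_j)\|\le(qC_1(j+1))^\nu$. Hence for a suitable $C_3$ the element $p^{C_3+j}\ell_t(g_j)$ has norm at most $p^{-\lfloor j/2\rfloor}$. By~\eqref{dets} it lies in $p^{-N(j+1)}W(N(j+1),L)$ with $N=C_1C_2q^s$. By Lemma~\ref{lem:W}(ii) it lies in $W(C_4q^s,C_4q^s)$. We sum over $j$ and obtain an $(r+1)\times r$ matrix $Y_s$ with entries in $W(C_4q^s,C_4q^s)$ such that
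\begin{equation}\label{presentation}
p^{C_3}u_s\,\varphi^s(\theta^iA_s)=\sum_{t=1}^r(Y_s)_{it}\,e_t\qquad(0\le i\le r)
\end{equation}
in $\cE$. Recall that $\|u_s\|=1$ and $\|e_t\|\le1$.

\medskip
\emph{Step 4. Passing to the limit.} Let $k$, with $0\le k\le r$, be the largest integer such that the $k\times k$ minors of $Y_s$ do not all tend to $0$ as $s\to\infty$ in $S$. The empty minor is $1$. After replacing $S$ by an infinite subset, one fixed $k\times k$ minor has norm at least some $\varepsilon>0$. Adjoin one more row to its $k$ rows. Let $z_s=(z_{s,0},\dots,z_{s,r})$ be the vector of signed maximal minors of the resulting $(k+1)\times k$ matrix, with zeros at the positions of the other rows. Then $\|z_s\|\ge\varepsilon$, and the entries of $z_s$ lie in $W(C_5q^s,C_5q^s)$ with $C_5=rC_4$. Each entry of $z_sY_s$ is either $0$ or, up to sign, a minor of $Y_s$ of size $k+1$. Hence $z_sY_s\to0$, and~\eqref{presentation} gives
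\[
\sum_{i=0}^rz_{s,i}\,\varphi^s(\theta^iA_s)\to0\qquad(s\in S,\ s\to\infty).
\]
By~\eqref{Uid} there is $0\le n_s<q^s$ such that $w_s=U^s(x^{-n_s}z_s)$ has norm at least $\varepsilon$, and then
\[
\sum_{i=0}^rw_{s,i}\,\theta^iA_s\to0 .
\]
By Lemma~\ref{lem:W}(iii) the entries of $w_s$ lie in the compact set $W(C_5,C_5)$. Along a subsequence $w_s$ converges to a vector $w\ne0$ with entries in $E^\dagger$, and $\sum_iw_i\,\theta^iA_s\to0$.

Finally, $A_s\to A_\infty$ coefficientwise in $\cO[[x]]$. For fixed $y\in\cE$ each coefficient of $yz$ is a continuous function of $z\in\cO[[x]]$ in the topology of coefficientwise convergence, since the coefficients of $y$ tend to $0$ at $-\infty$. Therefore $\sum_iw_i\,\theta^iA_\infty=0$.
\end{proof}

\section{Frobenius structure and weights}\label{sec:weights}

We keep the assumptions of Theorem~\ref{thm:main}. We may replace $K$ by a finite extension, and we assume that it contains $W(\F_q)$. Since $UA_s=\alpha A_{s+1}$, we have
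\[
UA_\infty=\alpha A_\infty .
\]
Let $M_\infty\subset\cE$ be the $E^\dagger$-span of the derivatives of $A_\infty$. By Proposition~\ref{prop:ode} its dimension is at most $r$.

\begin{proposition}\label{prop:frob}
The operator $\varphi$ maps every basis of $M_\infty$ to a basis of $M_\infty$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:mahler} we have $\varphi U=\chi_1(\theta)=\sum c_n\partial_n$ with $|c_n|\le p^{-\lfloor n/q\rfloor}$. Let $g\in M_\infty$. By Lemma~\ref{lem:growth} there is $C'$ such that the coordinates of $p^{C'}c_n\partial_ng$ satisfy the assumptions of Lemma~\ref{lem:W}(ii) with $j=n$, $c=2q$ and fixed $N,L$. So these coordinates lie in one compact module $W(N',N')$ and tend to $0$. It follows that $\varphi U(M_\infty)\subset M_\infty$.

By~\eqref{Uid} and the relation $U\theta=q\theta U$, the set $U(M_\infty)$ is a $\theta$-stable $E^\dagger$-subspace of $\cE$. It contains $A_\infty$, so it contains $M_\infty$. Hence $\varphi(M_\infty)\subset\varphi U(M_\infty)\subset M_\infty$.

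Let $\{g_t\}$ be a basis and suppose that $\sum y_t\,\varphi g_t=0$ with $y_t\in E^\dagger$. Then $\sum U(x^{-n}y_t)\,g_t=0$ for every $n$. These coefficients lie in $E^\dagger$, so they vanish, and $y_t=0$ by~\eqref{Uid}.
\end{proof}

Choose a basis of $M_\infty$ containing $A_\infty$. Choose $d$ such that the matrix of $\theta$, the matrix of $\varphi$ and the inverse of the latter have entries in $\cR_d$. The $\cR_d$-span $\cM\subset\cE$ of the basis is then a module with a connection and a compatible Frobenius isomorphism, that is, an overconvergent $F$-isocrystal on $X=X_d$ (\cite[\S2.5]{B}). It is stable under $U$, by~\eqref{Uid} and Lemma~\ref{lem:W}(iii).

For an overconvergent $F$-isocrystal $\cN$ on $X$ we trivialize the differentials by $dx/x$. Then $H^0(\cN)=\ker\theta$ and $H^1(\cN)=\cN/\theta\cN$, and Frobenius acts on these finite-dimensional spaces by $\varphi$ and $q\varphi$ respectively. We say that $\cN$ is \emph{pure of weight $w$} if its Frobenius eigenvalues at each closed point of degree $m$ are $q^m$-Weil numbers of weight $w$. We write $\cN(\lambda)$ for $\cN$ with Frobenius multiplied by a constant $\lambda$. The following facts are known.
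\begin{itemize}
\item[(W1)] After a finite extension of $K$, every absolutely irreducible $\cN$ has the form $\cN_0(\lambda)$, where $\cN_0$ has determinant of finite order. Such an $\cN_0$ is pure of weight $0$ and has $\ell$-adic companions for all $\ell\ne p$. (Abe \cite{A} and Lafforgue \cite{L}; see also \cite{Ke22}.)
\item[(W2)] Let $\cN$ be pure of weight $w$ and rank $n$. The eigenvalues of Frobenius on $H^0(\cN)$ are $q$-Weil numbers of weight $w$. Those on $H^1(\cN)$ are $q$-Weil numbers of weights between $w+1$ and $w+n+1$.
\end{itemize}
Let us recall how (W2) is obtained. The statement on $H^0$ follows by restriction to a point. For $H^1$ one reduces by d\'evissage and twisting to an object $\cN_0$ as in (W1). It has the same L-function as its companions. In both cohomology theories $H^1_c$ has weights at most $1$ and $H^2_c$ has weight $2$ (\cite{De}, \cite{Ke06a}), so by the trace formulas (see \cite{ELS}) the eigenvalues on $H^1_c$ agree. On the $\ell$-adic side they are $\ell$-adic units of integral weights between $1-n$ and $1$, by \cite[1.8.4 and 3.2.3]{De}. Poincar\'e duality \cite{Ke06b} then gives (W2).

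Enlarge $K$ so that all irreducible constituents of $\cM$ are absolutely irreducible and have the form described in (W1). The next proposition completes the proof of Theorem~\ref{thm:main}(i).

\begin{proposition}\label{prop:pure}
Every irreducible constituent of $\cM$ is pure of weight at least $1-r$.
\end{proposition}

\begin{proof}
Call a constituent $\cQ=\cQ_0(\lambda)$ \emph{good} if $\lambda$ is a $q$-Weil number of weight at least $1-r$. We must show that all constituents are good.

Suppose first that $\cQ$ is a subobject of $\cM$, so that $\cQ\subset\cE$. Taking the constant term is a linear form on $\cQ$. It is non-zero, because $\cQ$ is stable under multiplication by $x^{\pm1}$. It vanishes on $\theta\cQ$ and is invariant under $\varphi$. Hence $q$ is an eigenvalue of Frobenius on $H^1(\cQ)$. By (W2), $q/\lambda$ is a $q$-Weil number of weight at most $r+1$, so $\cQ$ is good.

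Now let $\cM'$ be a maximal subobject of $\cM$ with only good constituents, and suppose that $\cM'\ne\cM$. Choose $\cM'\subset\cM''\subset\cM$ such that $\cQ=\cM''/\cM'=\cQ_0(\lambda)$ is irreducible. It is not good. Put $\mathcal H=\cQ^\vee\otimes\cM'$. By (W2), every eigenvalue of Frobenius on $H^0(\mathcal H)$ or $H^1(\mathcal H)$ has the form $\beta/\lambda$, where $\beta$ is a $q$-Weil number of weight at least $1-r$. None of them equals $1$, because $\cQ$ is not good. The class of the extension $\cM''$ in $H^1(\mathcal H)$ is fixed by Frobenius, so it vanishes. The horizontal splittings thus form an affine space under $H^0(\mathcal H)$, and Frobenius has a fixed point on it. Therefore $\cQ$ is isomorphic to a subobject of $\cM$, which contradicts the first part of the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
If $A_\infty=\theta^lH$ with $H\in\cM$, then $\alpha^sA_\infty=q^{ls}\theta^lU^sH$ for all $s$, and so $l\le\ord_q\alpha$. Take such a representation with $l\ge0$ maximal. Then $\theta^l(UH-q^{-l}\alpha H)=0$. It follows that
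\[
UH-q^{-l}\alpha H=(1-q^{-l}\alpha)H_0,
\]
where $H_0$ is the constant term of $H$. If the right-hand side is not zero, then $l\ge1$ and $1\in\cM$, and we replace $H$ by $H-H_0$. So we may assume that $UH=q^{-l}\alpha H$. By the maximality of $l$, the class of $H$ in $H^1(\cM)$ is not zero. Since $U\varphi=1$, the operator $U$ acts on $H^1(\cM)$ as $q$ times the inverse of Frobenius. Hence $q^{l+1}/\alpha$ is an eigenvalue of Frobenius on $H^1(\cM)$. By Proposition~\ref{prop:pure} and (W2) it is a $q$-Weil number of weight at least $2-r$. Thus $\alpha$ is a $q$-Weil number of weight at most $r+2l$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Put $A=\sum_{n\ge1}a_nx^n$. Condition~\eqref{ASD} says that $P(U)A\in\theta^k\cB$, so $P$ is the minimal polynomial of $U$ at the class of $A$ in $\cB/\theta^k\cB$. This does not change when $K$ is enlarged, so we may assume that a given root $\alpha$ lies in $K$. Write $P=(T-\alpha)P_1$. The series $A'=P_1(U)A=\sum a_n'x^n$ is bounded and holonomic. It does not lie in $\theta^k\cB$, and $(U-\alpha)A'=\theta^kH$ with $H\in\cB$.

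If $|\alpha|\le q^{-k}$, induction on $\ord_p(n)$ and the ultrametric inequality show that $a_n'/n^k$ is bounded, which is a contradiction. So $|\alpha|>q^{-k}$ and $\alpha-q^kU$ is invertible on $\cB$. Put $H'=(\alpha-q^kU)^{-1}H$ and $G=A'+\theta^kH'$. Then $G\ne0$ and $UG=\alpha G$; in particular $|\alpha|\le1$. Moreover,
\[
\alpha^{-s}U^sA'=G-(q^k/\alpha)^s\,\theta^kU^sH'\to G .
\]
So Theorem~\ref{thm:main} applies to $A'$.
\end{proof}

\section{Constructing holonomic formal group laws}\label{sec:construction}

We begin with Weil numbers of weight one.

\begin{lemma}\label{lem:curve}
Let $\beta$ be a $q$-Weil number of weight $1$ which is an algebraic integer. Over a suitable $K$ there is a non-zero $G\in x\cB$ with $UG=\beta G$ such that, for every $k\ge1$, the coset $G+\theta^k\cB$ contains an algebraic power series.
\end{lemma}

\begin{proof}
By the Honda--Tate theorem \cite{T}, $\beta$ is an eigenvalue of Frobenius of an abelian variety over $\F_q$. By \cite{G} this variety is a quotient of the Jacobian of a smooth projective curve $C_0$ over $\F_q$ with a rational point $O_0$. So $q/\beta$ is an eigenvalue of Frobenius on $H^1(C_0)$. Lift $(C_0,O_0)$ to a smooth projective curve $C$ over $R=W(\F_q)$ with a section $O$.

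Choose a non-empty divisor $Z\subset C$, \'etale over $R$ and disjoint from $O$, and a regular function $x$ on $C\setminus Z$ which vanishes on $O$ and reduces to a local parameter at $O_0$. Enlarge $Z$ by \'etale lifts of the remaining zeros of $x$ and of $dx$ on the special fibre. Let $\mathcal S$ be the weak completion of the coordinate ring of $C\setminus Z$. Expansion at $O$ embeds $\mathcal S$ in $R[[x]]$. We have $\mathcal S=R\oplus x\mathcal S$, and the module of differentials is $\mathcal S\,dx$. Since $x$ is \'etale modulo $p$, the substitution $\varphi$ preserves $\mathcal S$, and $\mathcal S$ is free over $\varphi(\mathcal S)$ with basis $1,x,\dots,x^{q-1}$ (see \cite{vdP} for these properties of weak completions). Hence $U$ preserves $\cV=x\mathcal S\otimes K\subset x\cB$.

The map $y\mapsto y\,dx/x$ identifies $\cV/\theta\cV$ with the first Monsky--Washnitzer cohomology of the special fibre of $C\setminus Z$. This finite-dimensional space contains $H^1(C_0)$, and $U$ acts on it as $q$ times the inverse of Frobenius. So $U-\beta$ is not surjective on $\cV/\theta\cV$, and therefore not surjective on $\cV$. By~\eqref{Uid}, $U$ is a Dwork operator, hence it is nuclear \cite{M}. This implies that $\cV$ is the direct sum of two $U$-stable subspaces, with $U-\beta$ nilpotent on the first and bijective on the second. The first one is non-zero, and we obtain $0\ne G\in\cV$ with $UG=\beta G$.

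By the comparison theorem \cite{BC}, every class in $\cV/\theta\cV$ is represented by an algebraic differential on the generic fibre of $C\setminus Z$. Thus $\cV=\cV_{\rm alg}+\theta\cV$, where $\cV_{\rm alg}$ is the space of algebraic series in $\cV$. This space is stable under $\theta$, so $\cV=\cV_{\rm alg}+\theta^k\cV$ for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
For large $m$ the number $q^m\alpha$ is an algebraic integer, and a $q$-Weil number of some weight $w>0$. Let $\beta$ be a $w$th root of it, and let $G=\sum_{n\ge1}g_nx^n$ be given by Lemma~\ref{lem:curve}. The sequence $t_n=n^{-m}g_n^{\,w}$ is non-zero and satisfies $t_{qn}=\alpha t_n$. It is bounded, because it is bounded for $q\nmid n$ and $|\alpha|\le1$.

Choose an algebraic series $\sum_{n\ge1} u_nx^n$ in $G+\theta^{k+m}\cB$ and put $a_n=n^{-m}u_n^{\,w}$. This sequence is holonomic, as a termwise product of holonomic sequences. We have $a_n-t_n=O(|n|^k)$. So $\{a_n\}$ is bounded and satisfies~\eqref{ASD} with $P=T-\alpha$. It does not satisfy~\eqref{ASD} with $P=1$, since $|\alpha|>q^{-k}$.
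\end{proof}

For the proof of Theorem~\ref{thm:fg} put $K_0=R[1/p]$. We need two parts of the functional equation lemma (\cite[\S2.2]{H}, \cite{Ho70}).
\begin{itemize}
\item[(F1)] For $u\in xR[[x]]$ and $v\in xK_0[[x]]$, one has $f(u)-f(v)\in pR[[x]]$ if and only if $u-v\in pR[[x]]$.
\item[(F2)] If $g\in xK_0[[x]]$ and $\Psi_F(\sigma)g\in pR[[x]]$, then $g=f(u)$ for some $u\in xR[[x]]$.
\end{itemize}
Since $h<\infty$, the series $f$ is unbounded by \cite[Theorem 2(i)]{V}, and every root $\xi$ of $P_F$ has $\ord_q\xi=1/h$.

\begin{proof}[Proof of Theorem~\ref{thm:fg}]
Write $P_F=\sum_{i=0}^D\gamma_iT^i$. The sum of the series $[\gamma_i](x^{q^i})$ in the formal group vanishes modulo $p$. By (F1), $P_F(\varphi)f$ is bounded.

\medskip
$\Rightarrow$ We may assume that $f$ is holonomic. Put $A=\theta f=\sum b_{n-1}x^n\in\cB$. Applying $U^D\theta$ to $P_F(\varphi)f$ gives $\sum_i\gamma_iq^iU^{D-i}A\in\theta\cB$. Also $A\notin\theta\cB$, because $f$ is unbounded. The polynomial $T^DP_F(q/T)$ is irreducible over $\Q_p$, and the minimal polynomial of $U$ at the class of $A$ is a non-constant factor of it. By the Corollary, $q/\xi$ is a $q$-Weil number for some root $\xi$ of $P_F$. Hence so are $\xi$ and all its conjugates.

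\medskip
$\Leftarrow$ Let $\xi$ be a root of $P_F$. Apply Theorem~\ref{thm:converse} with $\alpha=q/\xi$ and $k=1$, and put $g=\sum_{n\ge1}a_nx^n/n$. This series is holonomic and unbounded. Both $Ug-\xi^{-1}g$ and $\varphi Ug-g$ are bounded. So $\varphi g-\xi g$ is bounded, and hence so is $P_F(\varphi)g$. Replacing $g$ by one of its components in a basis of $K$ over $K_0$, we obtain an unbounded holonomic $g\in xK_0[[x]]$ for which $P_F(\varphi)g$ is bounded.

The twisted polynomial ring $K_0[\sigma]$ acts on $xK_0[[x]]$ modulo bounded series, and $\varphi$ is a central power of $\sigma$. The quotient $\mathcal A=K_0[\sigma]/(P_F(\varphi))$ is a cyclic algebra over the field $\Q_p(\xi)$, so it is simple. The classes of holonomic series which are killed by $P_F(\varphi)$ form an $\mathcal A$-module, and we have just seen that it is not zero. The class of $f$ generates another non-zero $\mathcal A$-module. As $\mathcal A$ is simple, there is a non-zero homomorphism from the second module to the first. The image of the class of $f$ is represented by an unbounded holonomic series $g_1$ such that $\Psi_F(\sigma)g_1$ is bounded. After multiplying $g_1$ by a power of $p$, (F2) gives $g_1=f(u)$ with $u\in xR[[x]]$. By (F1) the reduction $\bar u$ modulo $p$ is not zero.

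It remains to turn $u$ into a coordinate. We change it in three steps, keeping $f(u)$ holonomic and $\bar u\ne0$.

Suppose that $\bar u'=0$. Then $u\equiv v(x^p)$ modulo $p$ for some $v\in xR[[x]]$. Write $f(u)=\sum d_nx^n$. By (F1) the holonomic series $\sum d_{pn}x^n$ is congruent to $f(v)$ modulo $p$. By (F1) again it equals $f(\tilde v)$ with $\tilde v\equiv v$ modulo $p$. Replacing $u$ by $\tilde v$ divides the order of vanishing of $\bar u$ by $p$. After finitely many such replacements we have $\bar u'\ne0$.

Let $n_0$ be the order of vanishing of $\bar u'$. Choose $e>n_0$ such that $n=n_0+e$ is prime to $p$. Replace $u$ by the difference of $u(x+x^e)$ and $u(x)$ in the formal group. This difference is a unit multiple of $u(x+x^e)-u(x)=u'(x)x^e+O(x^{2e})$. So now $\bar u=cx^n+\cdots$ with $c\ne0$.

The sum in the formal group of the series $u(\zeta x)$, over all $n$th roots of unity $\zeta$, has the form $v(x^n)$ with $v\in xR[[x]]$. We have $\bar v=ncx+\cdots$, and $f(v)$ is holonomic because $f(v(x^n))=\sum_\zeta f(u(\zeta x))$. After multiplying the variable by a unit we have $v=x+\cdots$. The law $v^{-1}(F(v(x),v(y)))$ is strictly isomorphic to $F$, and its logarithm $f(v)$ is holonomic.
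\end{proof}

\section{Applications and examples}\label{sec:appl}

In the first two applications we use the following observation. Suppose that $a_n\in\cO$, that $a_0=0$ and $a_1=1$, and that for some unit $\alpha$ one has
\begin{equation}\label{twoterm}
a_{qn}\equiv\alpha\,a_n\mod pn\,\cO\qquad(n\ge1).
\end{equation}
Then $\alpha^{-s}a_{nq^s}$ converges for every $n$, and the limit is a unit for $n=1$. If the sequence is holonomic of order at most $r$, Theorem~\ref{thm:main} shows that $\alpha$ is a $q$-Weil number of weight at most $r$.

\subsection{Formal group laws of height one}

\begin{proposition}
Let $\sum b_nx^n\,dx$ be the canonical invariant differential of a formal group law over $\Z_p$, with $p\nmid b_{p-1}$. If $\{b_n\}$ is holonomic of order at most $r$, then the limit~\eqref{limit} is a $p$-Weil number of weight at most $r$.
\end{proposition}

\begin{proof}
The law has height one by \cite[Theorem 2]{V}. Its functional equation $(p-\alpha\sigma)f\in p\Z_p[[x]]$ gives~\eqref{twoterm} with $q=p$ and $a_n=b_{n-1}$.
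\end{proof}

The bound on the weight can be attained. For the K3 surface in \cite[\S4.2]{V} we have $\sum b_nx^n=\sum\binom{2n}{n}^2x^{4n}$, so $r=2$. For $p\equiv1$ modulo $4$ the limit is $-\Gamma_p(\frac14)^4$, which has weight $2$.

\subsection{Dwork's congruences}

Let $B(x)=\sum b_nx^n\in1+x\Z_p[[x]]$ and put $B_n(x)=\sum_{i<n}b_ix^i$. One says that $B$ satisfies Dwork's congruences if
\begin{equation}\label{dwork}
\frac{B(x)}{B(x^p)}\equiv\frac{B_{mp^s}(x)}{B_{mp^{s-1}}(x^p)}\mod p^s\Z_p[[x]]\qquad\text{for all }m,s\ge1 .
\end{equation}
They hold for many hypergeometric series \cite{Dw69}, and for the constant terms of powers of a Laurent polynomial whose Newton polytope has the origin as its only interior lattice point \cite{MV,BV}. In those cases the limit of the right-hand side computes unit roots of zeta functions. Samol and van Straten \cite{SvS} used such limits to attach Frobenius polynomials to Calabi--Yau differential operators directly. We can show that the limits are always Weil numbers.

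\begin{proposition}
Suppose that $B$ is holonomic of order at most $r$ and satisfies~\eqref{dwork}. Let $z\in W(\F_q)$ satisfy $z^q=z$, and assume that $B_p(z)$ is a unit. Then
\[
\alpha(z)=\lim_{s\to\infty}B_{q^{s+1}}(z)/B_{q^s}(z)
\]
exists and is a $q$-Weil number of weight at most $r$.
\end{proposition}

\begin{proof}
The congruences~\eqref{dwork} imply congruences between polynomials
\[
B_{mp^s}(x)\,B_{p^{s-1}}(x^p)\equiv B_{p^s}(x)\,B_{mp^{s-1}}(x^p)\mod p^s .
\]
The case $s=1$ shows that all $B_{p^j}(z^{p^i})$ are units. The case $m=p$ shows that the ratios $B_{p^s}(z)/B_{p^{s-1}}(z^p)$ converge to a unit $\omega(z)$, and that the $s$th ratio is congruent to $\omega(z)$ modulo $p^s$. The general case now gives $B_{pn}(z)\equiv\omega(z)B_n(z^p)$ modulo $pn$. By iteration, $a_n=B_n(z)$ satisfies~\eqref{twoterm} with $\alpha=\omega(z)\omega(z^p)\cdots\omega(z^{q/p})$, and this number is the limit $\alpha(z)$. Finally, $\sum a_nx^n=xB(zx)/(1-x)$ is holonomic of order at most $r$.
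\end{proof}

\subsection{Laws with and without holonomic coordinates}

Over $\Z_p$ there are uncountably many strict isomorphism classes of formal group laws of each finite height. By Theorem~\ref{thm:fg} only countably many of them contain a holonomic law, although we allow arbitrary $p$-adic coefficients in the differential equation. For example, no change of coordinate over $\Z_p$ makes the logarithm $\sum_s(1+p)^sx^{p^s}/p^s$ holonomic.

Let $F_L$ be the formal group law attached to a formal Euler product $L(s)$ as in \cite[\S4.1]{V}, and assume that it is $p$-integral of finite height. By \cite[Proposition 3]{V} the numbers $p/\xi$, where $\Psi_{F_L}(\xi)=0$, are the reciprocal roots of valuation less than $1$ of the Euler factor at $p$. So $F_L$ has a holonomic coordinate over $\Z_p$ if and only if these reciprocal roots are $p$-Weil numbers.

Lastly, let $\gamma$ be the unit root of an ordinary elliptic curve over $\F_p$. By Theorem~\ref{thm:fg} the law with characteristic polynomial $p-\gamma^{-1}T$ has a holonomic coordinate. The number $\gamma^{-1}$ has weight $-1$, so it is not an eigenvalue of Frobenius on the cohomology of any smooth projective variety. Thus one cannot require in Theorem~\ref{thm:main} that $\alpha$ be an algebraic integer. We do not know whether this can be required when all $a_n$ are rational integers.

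\end{document}
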